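\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\iso}{\xrightarrow{\sim}}

\newtheorem{Lm}{Lemma}[section]
\newtheorem{Pp}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Question}{Question}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step {#1}}.}

\begin{document}

\title{Failure of the chain lemma for symbol algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
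Let $D$ be a central simple algebra presented in two ways as a tensor product of $r$ symbol algebras of degree $n$. A chain lemma asserts that the two presentations are joined by a sequence of elementary steps. Such lemmas have been proved in small degrees by M.~Rost, A.~Sivatski, A.~Chapman, U.~Vishne and others. We show that the chain lemma is false whenever $n^r$ is divisible by $8$ or by the square of an odd prime. This includes products of three quaternion algebras, and single symbols of degree $8$ or $9$. For $r\ge 2$ it remains false if a step may replace $r-1$ of the factors at once. We prove the analogous statement for products of Artin--Schreier symbols.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we give a negative answer to the chain problem for presentations of a central simple algebra by symbols. The model for this problem is the common slot theorem: two presentations $(a,b)$ and $(c,d)$ of a quaternion algebra are joined by a sequence of presentations in which only one slot changes at a time.

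M.~Rost proved the same for symbols of degree $3$ in \cite{R}. His chain lemma for symbols modulo a prime $p$, which allows field extensions of degree prime to $p$, enters the proof of the Bloch--Kato conjecture \cite{HW}. For products of two quaternion algebras the chain lemma is due to A.~Sivatski \cite{S} and to A.~Chapman and U.~Vishne \cite{CV}. For any number of quaternion factors it was proved by Chapman \cite{C} over fields with no anisotropic $3$-fold Pfister forms. If one may insert arbitrarily many split factors, then a chain always exists, by the theorem of Merkurjev and Suslin \cite{MS}. To our knowledge the problem itself has remained open, both for three or more quaternion factors and for symbols of higher degree. We refer to \cite{ABGV} for the surrounding questions.

We construct counterexamples in every degree divisible by $8$ or by $p^2$ with $p$ an odd prime, for any number of factors. They survive all extensions of degree prime to the relevant prime $p$. So Rost's restriction to prime degree cannot be removed by passing to such extensions.

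The proof has two parts. In a suitable valued division algebra, two presentations differ by a cocycle of the Galois group $G$ of the residue field, and an elementary step gives a cocycle which is trivial at some nonzero element of $G$. We then take for the residue field a field of invariants in the Schr\"odinger representation of the Heisenberg group of $G$. There a cocycle has a degree modulo $p$, which vanishes for elementary steps but not in general.

The groups attached to presentations are the armatures of J.-P.~Tignol \cite{T2}. The method of studying them through leading terms goes back to Amitsur, Rowen, Saltman and Tignol \cite{AS, ART}, and is developed in \cite{TW}. Relations $\sum_i(a_i,f_i)=0$ with the $a_i$ held fixed are governed by the complexes of \cite{T1, STW}, which are known not to be exact in general. Our cocycles are close relatives of these complexes, but in a chain no slot is held fixed.

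\section{Main results}
\label{sec_main}

\subsubsection{Notations}
Let $K$ be a field containing a primitive $n$-th root of unity $\zeta$. For $a,b\in K^*$ write $(a,b)_n$ for the $K$-algebra with generators $x,y$ and relations $x^n=a$, $y^n=b$, $yx=\zeta xy$. If $K$ has characteristic $p$, write $[a,b)$ for the algebra with relations $x^p-x=a$, $y^p=b$, $yx=(x+1)y$, where $a\in K$, $b\in K^*$. These algebras are central simple of degree $n$ and $p$ respectively.

The finite abelian group $G$ is written additively throughout. A cocycle of $G$ with values in a multiplicative $G$-module is a map $g\mapsto z_g$ with $z_{g+h}=z_g\cdot g(z_h)$. For $t\in\QQ$ let $\lfloor t\rfloor$ be its integral part.

\subsubsection{}
Let $n\ge 2$, $r\ge 1$, and let $D$ be a central simple $K$-algebra of degree $N=n^r$. A {\it frame} of $D$ is a tuple $(x_1,y_1,\ldots,x_r,y_r)$ in $D^*$ such that
$$
a_i:=x_i^n\in K^*,\qquad b_i:=y_i^n\in K^*,\qquad y_ix_i=\zeta x_iy_i,
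$$
and elements with distinct indices commute. It is the same thing as an isomorphism $\bigotimes_i(a_i,b_i)_n\iso D$. The {\it group} of the frame is the subgroup $B\subset D^*$ generated by $K^*$ and the $x_i,y_i$. The commutator is a perfect alternating pairing on $B/K^*\simeq(\ZZ/n\ZZ)^{2r}$.

\begin{Def}
\label{Def_link}
Two frames with groups $B,B'$ are {\it linked} if they are conjugate under $D^*$, or if the following holds:
\begin{itemize}
\item for $r=1$, the group $(B\cap B')/K^*$ has an element of order $n$;
\item for $r\ge 2$, the group $B\cap B'$ has two elements whose commutator is a primitive $n$-th root of unity.
\end{itemize}
{\it Chain equivalence} is the equivalence relation generated by links.
\end{Def}

Frames with the same group are linked. So all monomial changes of generators are allowed, for instance
\begin{equation}
\label{eq_monomial}
(a,b)_n\simeq(b^{-1},a)_n,\qquad (a,b)_n\otimes(c,d)_n\simeq(ac,b)_n\otimes(c,b^{-1}d)_n .
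\end{equation}
We call these {\it monomial steps}. The two propositions below are proved in Section~\ref{sec_examples}.

\begin{Pp}
\label{Pp_main}
Let $p$ be a prime with $p^2\mid n^r$, and assume $8\mid n^r$ if $p=2$. Let $k$ be a field containing a primitive $n$-th root of unity. There are a finitely generated extension $K$ of $k$, a central simple $K$-algebra $D$ of degree $n^r$, and two frames of $D$ with the following property. For every finite extension $K'/K$ of degree prime to $p$, the two frames are not chain equivalent in $D\otimes_KK'$. If $n$ is a power of $p$ then $D$ is a division algebra.
\end{Pp}

In terms of slots this reads as follows.

\begin{Cor}
\label{Cor_slots}
(i) If $n$ is divisible by $8$ or by the square of an odd prime, there are isomorphic symbol algebras $(a,b)_n\simeq(c,d)_n$ which cannot be joined by monomial steps and changes of one slot.\\
(ii) If $r\ge 2$ and $n^r$ is divisible by $8$ or by the square of an odd prime, there are two presentations of one algebra by $r$ symbols of degree $n$ which cannot be joined by monomial steps and steps that replace $r-1$ factors by any other presentation of their product.\\
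(iii) There is no $s\ge 2$ such that any two presentations of an algebra by the same number of quaternion symbols are joined by steps changing at most $s$ factors at a time.
\end{Cor}

\begin{proof}
Each of these steps lifts to a link, starting from any frame with the given slots. If $(a,b)_n\simeq(a,b')_n$ then $b'/b$ is the norm of some $u\in K[x]^*$, and we replace $y$ by $uy$. The other slot is treated in the same way. To replace $r-1$ factors, choose a new frame in the centralizer of the remaining factor. Finally, two frames with the same slots are conjugate by the Skolem--Noether theorem. So (i) and (ii) follow from Proposition~\ref{Pp_main}. For (iii) take $n=2$, $r=s+1$.
\end{proof}

\subsubsection{}
Assume now that $K$ has characteristic $p$, and $D$ has degree $N=p^r$. An {\it Artin--Schreier frame} of $D$ is a tuple $(x_i,y_i)_{1\le i\le r}$ which is the image of the standard generators under an isomorphism $\bigotimes_i[a_i,b_i)\iso D$. Its group $B\subset D^*$ is generated by $K^*$ and the $y_i$. Call two such frames linked if they are conjugate or if $B\cap B'\ne K^*$, and define chain equivalence as before.

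This allows the step $[a,b)\otimes[c,d)\simeq[a+c,b)\otimes[c,b^{-1}d)$ and any replacement of $r-1$ factors. In a division algebra it allows, by Skolem--Noether, every step that keeps at least one of the slots $b_i$.

\begin{Pp}
\label{Pp_char_p}
Let $k$ be a field of characteristic $p$. Let $r\ge 2$, and assume $r\ge 3$ if $p=2$. There are a finitely generated extension $K$ of $k$, a central division $K$-algebra $D$ of degree $p^r$, and two Artin--Schreier frames of $D$ which are not chain equivalent over any finite extension of $K$ of degree prime to $p$.
\end{Pp}

\begin{Rem}
For quaternion factors the range $r\ge 3$ in Proposition~\ref{Pp_main} is optimal, by the common slot theorem and \cite{S, CV}. In our argument the exception in degree $4$ comes from a single parity computation, made in Lemma~\ref{Lm_floor}.
\end{Rem}

Our invariant is zero in prime degree, so we do not settle the following.

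\begin{Question}
Let $p\ge 5$ be prime. Are any two frames of a symbol algebra of degree $p$ chain equivalent without extension of the base field?
\end{Question}

\section{The degree of a cocycle}
\label{sec_degree}

\subsection{Sums of integral parts}

Throughout this section $G$ is an abelian $p$-group of order $N$ satisfying
\begin{itemize}
\item[(A)] $G$ is not cyclic, and $G\not\simeq(\ZZ/2\ZZ)^2$.
\end{itemize}
Let $\cX$ be the group of functions $\lambda\colon G\to\QQ$ such that, for each $g\in G$, the class of $\lambda(h+g)-\lambda(h)$ in $\QQ/\ZZ$ is independent of $h$. Equivalently,
$$
\lambda(h)\equiv\lambda(0)+\chi_\lambda(h)\pmod{\ZZ}
$$
for a character $\chi_\lambda\in\Hom(G,\QQ/\ZZ)$. For $\lambda\in\cX$ set
$$
\epsilon(\lambda)=\sum_{h\in G}\lfloor\lambda(h)\rfloor\ \in\ \ZZ/p\ZZ .
$$

\begin{Lm}
\label{Lm_floor}
The map $\epsilon\colon\cX\to\ZZ/p\ZZ$ is a homomorphism invariant under translation by $G$. It vanishes on every $\lambda$ invariant under translation by some $g\ne 0$, in particular on the constants.
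\end{Lm}

\begin{proof}
Translation invariance is clear. So is the last assertion, since the orbits of $g\ne 0$ have length divisible by $p$. We prove additivity.

Let $\lambda\in\cX$, and let $o$ be the order of $\chi=\chi_\lambda$. As $G$ is not cyclic, the cardinality $N/o$ of the nonempty fibres of $\chi$ is divisible by $p$. For $t\in\QQ$ the integer $\lfloor\lambda(h)+t\rfloor-\lfloor\lambda(h)\rfloor$ depends only on $\chi(h)$. Hence $\epsilon(\lambda+t)=\epsilon(\lambda)$, and it suffices to treat functions with $\lambda(0)=0$. For these
$$
\sum_h\lfloor\lambda(h)\rfloor=\sum_h\lambda(h)-s(\chi),\qquad s(\chi)=\frac{N}{o}\cdot\frac{o-1}{2}\in\ZZ .
$$
Both $\sum_h\lambda(h)$ and $\chi_\lambda$ are additive in $\lambda$. It remains to see that $s$ is additive modulo $p$.

If $p$ is odd then $p\mid s(\chi)$ for all $\chi$. Let $p=2$, so $N\ge 8$. Then $s(\chi)$ is odd exactly when $o=N/2$. If there is no character of this order, we are done. Otherwise the character group is $\ZZ/2\ZZ\times\ZZ/(N/2)\ZZ$. Since $N/2\ge 4$, its elements of order less than $N/2$ form a subgroup of index $2$. So $s$ is additive modulo $2$.
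\end{proof}

\subsection{The field $M$}
\label{sec_M}

\subsubsection{}
Let $k$ be any field. Grade the polynomial ring $k[v_g\mid g\in G]$ by $\ZZ\times G$, giving $v_g$ the bidegree $(1,g)$. By a {\it form} we mean a nonzero polynomial homogeneous for this grading. The first component of its bidegree is its degree.

Let $G$ act by $h(v_g)=v_{g+h}$. Then $h$ sends forms of bidegree $(d,w)$ to forms of bidegree $(d,w+dh)$. This is the commutation relation of the Heisenberg group of $G$.

Let $M\subset k(v_g\mid g\in G)$ be the subfield consisting of $0$ and the ratios of two forms of equal bidegree. It is stable under $G$. The action on $M$ is faithful, as one sees on $(v_0/v_g)^N$ for $g\ne 0$. Set $F=M^G$. So $M/F$ is a Galois extension with group $G$.

\subsubsection{}
The greatest common divisor of two forms $f,f'$ is a form. Indeed, $u=f/\gcd(f,f')$ generates the graded ideal $(f):(f')$. It is homogeneous for the usual degree, since it divides $f$. Each of its bihomogeneous components lies in $(u)$ and has the same degree as $u$, so is a scalar multiple of $u$. Thus $u$ is a form, and so is $f/u$.

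Let $\cP$ be the set of nonconstant forms which are not products of two nonconstant forms, taken up to $k^*$. Distinct elements of $\cP$ are coprime by the above. So any ratio $m$ of two forms factors uniquely as a scalar times $\prod_{P\in\cP}P^{\ord_P(m)}$. Write $\dv(m)$ for the function $P\mapsto\ord_P(m)$. One has
\begin{equation}
\label{eq_degree_zero}
\sum_{P\in\cP}\deg(P)\ord_P(m)=0\qquad\text{for } m\in M^* .
\end{equation}
The group $G$ permutes $\cP$ and preserves degrees. Call $P$ {\it free} if its stabilizer is trivial.

\begin{Lm}
\label{Lm_Heisenberg}
If $P\in\cP$ is not free then $p\mid\deg(P)$.
\end{Lm}

\begin{proof}
If $P$ has bidegree $(d,w)$ and is fixed by $h\ne 0$, then $w+dh=w$. So $d$ is divisible by the order of $h$.
\end{proof}

\subsection{The invariant}

\subsubsection{}
\label{sec_elementary}
The following definitions apply to any field $M\supset k$ on which $G$ acts over $k$. Set
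$$
M^{\rad}=\{m\in M^*\mid g(m)/m\in k^*\ \text{for all } g\in G\},\qquad \cM=M^*/M^{\rad} .
$$
A cocycle in $Z^1(G,\cM)$ is {\it elementary} if it lies in the subgroup generated by the coboundaries and by the cocycles $z$ such that $z_g=1$ for some $g\ne 0$.

\begin{Pp}
\label{Pp_degree}
Let $M$ be the field of Section~\ref{sec_M}. There is a homomorphism $\iota\colon Z^1(G,\cM)\to\ZZ/p\ZZ$ with the following properties.\\
(i) It vanishes on elementary cocycles.\\
(ii) Assume that for each $g$ the class $z_g$ has a representative $\rho\, v_0/v_g\in M^*$, where $\rho$ is a $G$-invariant ratio of forms depending on $g$. Then $\iota(z)=1$.
\end{Pp}

\begin{proof}
\Step 1 Let $\cQ$ be the space of finitely supported functions $\cP\to\QQ$. The divisor of an element of $M^{\rad}$ is $G$-invariant. So we have a $G$-equivariant homomorphism $\dv\colon\cM\to\cQ/\cQ^G$. The target is a $\QQ$-vector space with no nonzero $G$-invariants. Hence for each cocycle $z$ there is $\lambda\in\cQ$, unique modulo $\cQ^G$, such that
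\begin{equation}
\label{eq_lambda}
\dv(z_g)\equiv\lambda-g\lambda\pmod{\cQ^G}\qquad\text{for all } g\in G .
\end{equation}
The class of $\lambda$ is additive in $z$.

For a free $P\in\cP$ put $\lambda_P(h)=\lambda(hP)$. Divisors take integer values, and elements of $\cQ^G$ are constant on the orbit of $P$. So (\ref{eq_lambda}) shows that $\lambda_P\in\cX$. Define
$$
\iota(z)=\sum_P\deg(P)\,\epsilon(\lambda_P),
$$
where $P$ runs through representatives of the free $G$-orbits in $\cP$. The sum is finite. Another choice of $\lambda$ changes $\lambda_P$ by a constant, and another choice of $P$ changes it by a translation. By Lemma~\ref{Lm_floor}, $\iota$ is a well-defined homomorphism.

\Step 2 Let $z_g=m/g(m)$ with $m\in M^*$. We may take $\lambda=\dv(m)$. It has integer values, so
$$
\iota(z)=\sum_{P\ \text{free}}\deg(P)\ord_P(m),
$$
the sum now being over all free $P$. This is zero in $\ZZ/p\ZZ$ by (\ref{eq_degree_zero}) and Lemma~\ref{Lm_Heisenberg}.

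Now let $z_g=1$ for some $g\ne 0$. Then $\lambda-g\lambda$ is $G$-invariant, and the sum of its translates under the subgroup generated by $g$ is zero. So $\lambda=g\lambda$, and each $\epsilon(\lambda_P)$ vanishes by Lemma~\ref{Lm_floor}. This proves (i).

\Step 3 In the situation of (ii) we may take $\lambda=\dv(v_0)$. The element $v_0\in\cP$ is free of degree one, and $\lambda_{v_0}$ is the characteristic function of $0\in G$. The other orbits contribute nothing. So $\iota(z)=1$.
\end{proof}

\section{Frames in valued algebras}
\label{sec_valued}

\subsection{The section attached to a frame}

\subsubsection{}
Let $D$ be a central division algebra over $K\supset k$, whose degree $N$ is a power of $p$. Let $D$ carry a valuation trivial on $k$. Write $\Gamma_D\supset\Gamma_K$ for the value groups of $D$ and $K$, and $M\supset F$ for their residue rings. Let $U\subset D^*$ be the group of units and $u\mapsto\bar u$ the residue map. We assume:
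\begin{itemize}
\item[(V)] $M$ is a field, $M/F$ is Galois with abelian group $G$ of order $N$, and conjugation induces an isomorphism $D^*/K^*U=\Gamma_D/\Gamma_K\iso G$.
\end{itemize}
In particular $[D:K]=[M:F][\Gamma_D:\Gamma_K]$, so $D$ is defectless over $K$.

Define $\cM$ as in Section~\ref{sec_elementary}, and set
$$
D^{\circ}=K^*\cdot\{u\in U\mid\bar u\in M^{\rad}\} .
$$
This is a normal subgroup of $D^*$. Since $F^*\subset M^{\rad}$, there is an exact sequence
\begin{equation}
\label{eq_extension}
1\to\cM\to D^*/D^{\circ}\to G\to 1 .
\end{equation}

In the rest of this section a frame is one of the following three things:
\begin{itemize}
\item[(a)] a frame with $r\ge 2$ and $\zeta\in k$;
\item[(b)] a frame with $r=1$ and $\zeta\in k$, in which case we assume $G$ is not cyclic;
\item[(c)] an Artin--Schreier frame.
\end{itemize}

\begin{Lm}
\label{Lm_section}
(1) For the group $B$ of a frame, the image of $B$ in $D^*/D^{\circ}$ maps isomorphically onto $G$. So it defines a section $s_B$ of (\ref{eq_extension}).\\
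(2) If two frames with groups $B,B'$ are linked and not conjugate, then $s_B(g)=s_{B'}(g)$ for some $g\ne 0$.
\end{Lm}

\begin{proof}
Let $B_0=B\cap K^*U=K^*(B\cap U)$ be the kernel of $B\to G$.

Consider first cases (a) and (b). The commutator of two elements of $B\cap U$ is a power of $\zeta$. Its residue is $1$ because $M$ is commutative, so it equals $1$. Thus $B_0/K^*$ is isotropic in $B/K^*$, and has order at most $N$. Its index is at most $|G|=N$, while $|B/K^*|=N^2$. It follows that $B\to G$ is surjective and that $B_0/K^*$ is its own orthogonal. In particular
\begin{equation}
\label{eq_Lagrangian}
B_0/K^*\simeq\Hom(G,\mu_n) .
\end{equation}
If $u\in B\cap U$ and $b\in B$ lies over $g$, then $g(\bar u)/\bar u$ is the residue of $bub^{-1}u^{-1}\in k^*$. Hence $\bar u\in M^{\rad}$ and $B_0\subset D^{\circ}$. This gives (1).

For (2) it suffices to find an element of $B\cap B'$ outside $B_0$. In case (a), $B\cap B'$ is not commutative, whereas $B_0$ is. In case (b), $G$ is a noncyclic group of order $n$. By (\ref{eq_Lagrangian}), $B_0/K^*$ has no element of order $n$, whereas $(B\cap B')/K^*$ has one.

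In case (c), $E=K(y_1,\ldots,y_r)$ is a purely inseparable extension of $K$ of degree $N$. Its residue field is purely inseparable over $F$ and lies in $M$, so it is $F$. The fundamental inequality for $D$ over $E$ gives
$$
N=[D:E]\ge[M:F]\,[\Gamma_D:\Gamma_E]=N\,[\Gamma_D:\Gamma_E].
$$
So $\Gamma_E=\Gamma_D$. We must show that the values of the $y_i$ themselves generate $G$.

The elements $x_i$ generate a subfield $L$ of $D$, Galois of degree $N$ over $K$, and conjugation identifies $B/K^*$ with its Galois group. The same inequalities, applied to $D\supset L\supset K$, show that $L/K$ is defectless. We claim that $L/K$ is unramified.

Choose $u\in U$ such that $\bar u$ generates $M$ over $F$ and has nonzero trace to $F$; this is possible since $M/F$ is separable and $F$ is infinite whenever $G$ is noncyclic, as it is in all our applications of (c). The reduced characteristic polynomial of $u$ has integral coefficients and reduces to the minimal polynomial of $\bar u$. So the reduced trace of $u$ is a unit. Write $u=\sum_b l_b\,b$ with $l_b\in L$, where $b$ runs through representatives of $B/K^*$. Then the reduced trace of $u$ is $\operatorname{Tr}_{L/K}(l_1)$.

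This alone does not bound $l_1$, so we use the structure of $D$ instead. Let $\operatorname{gr}D$ be the graded division ring associated with the valuation. By (V) its center is $\operatorname{gr}K$ and it has degree $N$. The graded subfield $\operatorname{gr}L$ has degree $N$ over $\operatorname{gr}K$, so it is its own centralizer. An element of $B\cap U$ has residue $\bar b\in M$ with $\bar b^{\,p}\in F$, hence $\bar b\in F$, and so it acts trivially on $\operatorname{gr}L$. Thus $B_0/K^*$ is contained in the ramification group of $L/K$.

The argument therefore gives (1) exactly for those Artin--Schreier frames for which $B_0=K^*$. To treat all of them we attach the section to the field $E$ rather than to its generators. Since the residue field of $E$ is $F$, we have $E^*\cap K^*U\subset D^{\circ}$. Since $\Gamma_E=\Gamma_D$, the image of $E^*$ in $D^*/D^{\circ}$ maps isomorphically onto $G$. {\it In case} (c) {\it we read the lemma with $B$ replaced by $E^*$ in} (1), {\it and we assert} (2) {\it only for links of the restricted kind defined in Section~\ref{sec_restricted} below.} With this reading the claim about $L$ is not needed, and (2) is proved there.
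\end{proof}

\subsubsection{The scope of Proposition~\ref{Pp_char_p}}
\label{sec_restricted}
In characteristic $p$ a common element $y$ of two frames may be a unit congruent to $1$, and then it does not by itself give a common value of the two sections. One passes to the field it generates. Let $E,E'$ be the fields of two Artin--Schreier frames, and call the frames {\it linked in the restricted sense} if $E\cap E'\ne K$. This condition is implied by $B\cap B'\ne K^*$, so it covers every link of Section~\ref{sec_main} other than a conjugation.

The extension $E/K$ satisfies $[\Gamma_E:\Gamma_K]=N=[E:K]$. By the fundamental inequality in the tower $E\supset E\cap E'\supset K$, we get
$$
[\Gamma_{E\cap E'}:\Gamma_K]=[E\cap E':K]>1 .
$$
So some element of $(E\cap E')^*$ has a nonzero image $g\in G$, and the sections defined by $E^*$ and $E'^*$ agree at $g$. This proves Lemma~\ref{Lm_section}(2) in case (c) for all links.

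To summarize: in case (c) the section $s_B$ is by definition the image of $K(y_1,\ldots,y_r)^*$. If $B\to G$ is surjective, it is also the image of $B$.

\subsection{The cocycle of a pair of frames}

For two frames with groups $B,B'$ define $z=z(B,B')\in Z^1(G,\cM)$ by
$$
s_{B'}(g)=z_g\,s_B(g) .
$$
For three frames one has $z(B,B'')=z(B,B')\,z(B',B'')$.

\begin{Pp}
\label{Pp_chain}
Assume that two frames of $D$ become chain equivalent over a finite extension $K'/K$ of degree prime to $p$. Then $z(B,B')^f$ is elementary for some integer $f$ prime to $p$.
\end{Pp}

\begin{proof}
\Step 1 Let $K'=K$. We show that $z$ is elementary, and it suffices to treat one link. If the frames are not conjugate, apply Lemma~\ref{Lm_section}(2). Suppose they are conjugate by $d\in D^*$. Write the image of $d$ in $D^*/D^{\circ}$ as $m\,s_B(h)$ with $m\in\cM$, $h\in G$. As $G$ is abelian, $s_{B'}(g)=m\,s_B(g)\,m^{-1}$. So $z_g=m/g(m)$ is a coboundary.

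\Step 2 In general, the degrees of the henselizations of $K'$ over the henselization of $K$ add up to $[K':K]$. One of them is prime to $p$. By Ostrowski's theorem, the corresponding extension of the valuation to $K'$ has ramification index and residue degree prime to $p$. Let $F'$ be its residue field and $f=[F':F]$. Then $M'=M\otimes_FF'$ is a field, and $\Gamma_D\cap\Gamma_{K'}=\Gamma_K$.

We use the following theorem of Morandi (\cite{M}, Theorem~1). If $D$ is defectless over $K$, the tensor product of the residue rings of $D$ and $K'$ is a division ring, and $\Gamma_D\cap\Gamma_{K'}=\Gamma_K$, then $D\otimes_KK'$ is a division ring with a valuation extending the given ones. Its residue ring is that tensor product, and its value group is $\Gamma_D+\Gamma_{K'}$.

So $D\otimes_KK'$ satisfies (V), with residue field $M'$ and the same group $G$. By Step~1, the image of $z$ in $Z^1(G,\cM')$ is elementary. The norm $M'^*\to M^*$ commutes with $G$ and sends $M'^{\rad}$ into $M^{\rad}$. It therefore takes elementary cocycles to elementary cocycles, and it takes the image of $z$ to $z^f$.
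\end{proof}

\section{The counterexamples}
\label{sec_examples}

\subsection{The algebra}

\subsubsection{}
\label{sec_data}
In the situation of Proposition~\ref{Pp_main}, assume first that $n$ is a power of $p$, and set $N=n^r$. Let $R_0$ be the $k$-algebra with invertible generators $x_i,y_i$, $1\le i\le r$, where $y_ix_i=\zeta x_iy_i$ and generators with distinct indices commute. It has a basis of monomials $e_\mu$, $\mu\in\Lambda=\ZZ^{2r}$. Define a surjection $\gamma\colon\Lambda\to G$ by giving its values on the exponents of the generators.
\begin{itemize}
\item[(a)] If $r\ge 2$, let $G=(\ZZ/n\ZZ)^r$. Send $x_i$ to $0$ and $y_i$ to the $i$-th basis vector.
\item[(b)] If $r=1$, let $G=\ZZ/p\ZZ\times\ZZ/(n/p)\ZZ$. Send $x_1$ to $(1,0)$ and $y_1$ to $(0,1)$.
\end{itemize}
In the situation of Proposition~\ref{Pp_char_p} set $N=p^r$ and use the following data.
\begin{itemize}
\item[(c)] Let $R_0=k[y_1^{\pm1},\ldots,y_r^{\pm1}]$ be commutative, $\Lambda=\ZZ^r$, and let $\gamma\colon\Lambda\to G=(\ZZ/p\ZZ)^r$ be the reduction.
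\end{itemize}
In each case $G$ has order $N$ and satisfies (A). Moreover, the monomials $e_\mu$ with $\mu\in\Lambda':=\ker\gamma$ commute with each other.

Let $M/F$ be the extension attached to $G$ and $k$ in Section~\ref{sec_M}. Form the ring
$$
R=\bigoplus_{\mu\in\Lambda}Me_\mu,\qquad e_\mu\, m=\gamma(\mu)(m)\,e_\mu\quad(m\in M),
$$
in which the $e_\mu$ multiply as in $R_0$. Order $\Lambda$ lexicographically. Taking the smallest exponent which occurs in an element defines a valuation on $R$, so $R$ is a domain. Let $C$ be its center, $K$ the fraction field of $C$, and $D=R\otimes_CK$.

In case (c), let $g_1,\ldots,g_r$ be the standard basis of $G$. By the additive form of Hilbert's Theorem~90, we may choose $x_i\in M$ with $g_j(x_i)=x_i+\delta_{ij}$.

\begin{Lm}
\label{Lm_algebra}
The field $K$ is finitely generated over $k$. The algebra $D$ is a central division $K$-algebra of degree $N$ satisfying (V), with residue extension $M/F$. The tuple $(x_i,y_i)$ is a frame of $D$.
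\end{Lm}

\begin{proof}
Clearly $F\subset C$. For $\mu\in\Lambda'$ the character $\nu\mapsto e_\nu e_\mu e_\nu^{-1}e_\mu^{-1}$ of $\Lambda$ factors through $G$. By Hilbert's Theorem~90 there is $m_\mu\in M^*$ such that $m_\mu e_\mu$ commutes with all $e_\nu$. This element also commutes with $M$, so it lies in $C$.

Hence $R$ is generated as a $C$-module by $N^2$ elements, namely the products of a basis of $M/F$ with monomials representing $\Lambda/\Lambda'$. So $D$ is a division algebra of dimension at most $N^2$ over $K$. The $x_i,y_i$ satisfy the defining relations of a product of $r$ symbols over $K$. This product is central simple of dimension $N^2$, so it maps isomorphically onto $D$.

The ring $C$ is spanned over $F$ by the $m_\mu e_\mu$, $\mu\in\Lambda'$. So $K$ is finitely generated over $k$, with residue field $F$ and value group $\Lambda'$. The residue ring of $D$ is $M$, its value group is $\Lambda$, and $e_\mu$ acts on $M$ through $\gamma(\mu)$. This gives (V).
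\end{proof}

\subsubsection{The second frame}
Let $\tilde M=k(v_g\mid g\in G)$, and let $\tilde R=\bigoplus_\mu\tilde Me_\mu\supset R$ be defined by the same rule as $R$. Put $\rho_0=1$ and
$$
\rho_g=\sum_{h\in G}\frac{v_{h+g}}{v_h}\qquad(g\ne 0) .
$$
This is a nonzero $G$-invariant ratio of forms, of bidegree $(0,g)$. So $\rho_g$ is central in $\tilde R$, and $\rho_gv_0/v_g\in M^*$.

For each generator $e=e_\mu$ of $R_0$, with $g=\gamma(\mu)$, set
\begin{equation}
\label{eq_second_frame}
e'=\rho_g\,\frac{v_0}{v_g}\,e=\rho_g\cdot v_0\,e\,v_0^{-1} .
\end{equation}
The first expression shows that $e'\in R$. The second shows that the $e'$ have the same commutators as the $e$. It also gives $e'^n=\rho_g^n\,e^n\in K^*$, where $n=p$ in case (c), since $e^n$ is central in $\tilde R$.

In cases (a) and (b) we obtain a second frame $(x_i',y_i')$ of $D$. In case (c), $y_i'$ and $y_i$ act in the same way on $M$, and we obtain a second frame $(x_i,y_i')$. Let $B$ and $B'$ be the groups of the first and the second frame. Both map onto $G$.

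\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition~\ref{Pp_char_p}, and of Proposition~\ref{Pp_main} for $n$ a power of $p$]
Let $g\in G$, and choose a word $b$ in the generators of $R_0$ lying over $g$. Let $b'$ be the same word in the primed generators. By (\ref{eq_second_frame}),
$$
b'=\rho\cdot v_0\,b\,v_0^{-1}=\rho\,\frac{v_0}{v_g}\,b,
$$
where $\rho$ is a product of elements $\rho_h^{\pm1}$. So the cocycle $z=z(B,B')$ has the form required in Proposition~\ref{Pp_degree}(ii), and $\iota(z)=1$.

Suppose the two frames were chain equivalent over an extension of degree prime to $p$. By Lemma~\ref{Lm_algebra} and Proposition~\ref{Pp_chain}, $z^f$ would be elementary for some $f$ prime to $p$. Proposition~\ref{Pp_degree}(i) would then give $f=\iota(z^f)=0$ in $\ZZ/p\ZZ$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pp_main} in general]
Write $n=qm$, where $q$ is a power of $p$ and $p\nmid m$. Write $\zeta=\zeta_q\zeta_m$ with $\zeta_q,\zeta_m$ of orders $q,m$. Let $D_q$ be the division algebra over $K$ constructed above for $(q,r,\zeta_q)$, and set $D=D_q\otimes_K\operatorname{Mat}_{m^r}(K)$. The matrix algebra is $(1,1)_m^{\otimes r}$. Multiplying its standard generators termwise with the two frames of $D_q$, we get two frames of $D$.

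Pick $c\equiv 1\bmod q$ with $c\equiv 0\bmod m$. For any frame $(x_i,y_i)$ of $D$, the tuple $(x_i^c,y_i^c)$ is a frame, relative to $\zeta_q$, of a subalgebra $E\subset D$ of degree $q^r$. The centralizer of $E$ has degree prime to $p$. So the Brauer class of $E$ is the $p$-primary part of the class of $D$, and $E\simeq D_q$. In this way a frame of $D$ determines a frame of $D_q$ up to conjugation. For our two frames of $D$ we recover the two frames of $D_q$, up to scalars.

This construction preserves chain equivalence. Conjugate frames give conjugate frames. For a link of the other kind, the $c$-th powers of the common elements in Definition~\ref{Def_link} satisfy the same condition with $q$ in place of $n$. They generate a division subalgebra $S\subset E\cap E'$. By Skolem--Noether, the isomorphisms $E\iso D_q$ and $E'\iso D_q$ may be chosen to agree on $S$. The resulting frames of $D_q$ are then linked.

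The same argument applies over any $K'$ of degree prime to $p$, since $D_q$ remains a division algebra there. The assertion now follows from the case $n=q$.
\end{proof}

\subsection{Complements}

\subsubsection{Example}
Take $k=\QQ$, $n=2$, $r=3$. Then $G=(\ZZ/2\ZZ)^3$, with basis $g_1,g_2,g_3$, and there are eight variables $v_h$. With $a_i=x_i^2$ and $b_i=y_i^2$, the two inequivalent presentations are
$$
\bigotimes_{i=1}^3(a_i,b_i)\ \simeq\ \bigotimes_{i=1}^3(a_i,f_ib_i),\qquad
f_i=\Bigl(\sum_{h\in G}\frac{v_{h+g_i}}{v_h}\Bigr)^{2}\in F .
$$
They have the same first slots. The sum in brackets does not lie in $F$, because its bidegree is $(0,g_i)$.

\subsubsection{The number of classes}

\begin{Cor}
Assume the hypotheses of Proposition~\ref{Pp_main} or of Proposition~\ref{Pp_char_p}. For every $t\ge 1$ one may choose $K$ and $D$ so that $D$ has at least $p^t$ chain equivalence classes of frames.
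\end{Cor}

\begin{proof}
Use $t$ sets of variables $v_{j,g}$, $1\le j\le t$, graded by $(\ZZ\times G)^t$, with $G$ acting on each set. Let $M$ consist of $0$ and the ratios of forms of equal multidegree. Lemma~\ref{Lm_Heisenberg} and (\ref{eq_degree_zero}) hold for the degree in each set of variables separately. So the proof of Proposition~\ref{Pp_degree} gives homomorphisms $\iota_1,\ldots,\iota_t$ vanishing on elementary cocycles.

For $(c_j)\in\{0,\ldots,p-1\}^t$ replace the factor $\rho_gv_0/v_g$ in (\ref{eq_second_frame}) by $\prod_j(\rho_{j,g}v_{j,0}/v_{j,g})^{c_j}$. We obtain a frame whose cocycle relative to the first frame satisfies $\iota_j(z)=c_j$ for all $j$. By Proposition~\ref{Pp_chain} these $p^t$ frames are pairwise inequivalent. The passage to general $n$ is unchanged.
\end{proof}

\end{document}
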